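\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\la}{\langle}
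\newcommand{\ra}{\rangle}

\begin{document}

\title[Algebraic points on Hilbert modular leaves]{Algebraic points on Hilbert modular leaves via Hecke orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a leaf of a tautological foliation on a Hilbert modular variety contains at most one algebraic point. In other words, an abelian variety with real multiplication over $\Qb$ is determined by a single one of its period ratios. This is a quadratic case of Grothendieck's period conjecture, and we give two applications. Firstly, the automorphic functions of a non-arithmetic Fuchsian group and of a second, incommensurable group have only finitely many simultaneous algebraic values, provided that both groups have modular embeddings. Secondly, the ratio of the two Shimura periods determines a non-CM newform of weight two up to twist. The proof runs Baker's extrapolation along a Hecke orbit in an orthogonal Shimura variety of large dimension. It uses Faltings's isogeny theorem, the geometry of numbers, and the equidistribution of Hecke points.
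\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F\subset\R$ be a totally real field of degree $g$ with ring of integers $\cO$. The Hilbert modular variety $\SL_2(\cO)\backslash\fH^g$ carries $g$ tautological foliations, whose leaves are obtained by fixing one coordinate. These foliations are algebraic and defined over $\Qb$, but for $g\ge2$ their leaves are transcendental. For $g=2$ they are the exceptional objects in the birational classification of foliated surfaces \cite{McQ,MP}. This paper is about the algebraic points on their leaves.

The question has a classical model. Near a cusp, the Hilbert modular variety is covered by an open subset of the algebraic torus $\C^g/\cO$, where the foliations become linear. Each leaf in the torus contains at most one algebraic point. For $g=2$ this is the Gelfond--Schneider theorem with a real quadratic exponent, and in general it follows from Baker's theorem \cite{Baker}. Grothendieck's period conjecture predicts the same behaviour on the Hilbert modular variety itself.

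Transcendence theory on Shimura varieties began with Schneider's theorem on $j$ \cite{Schneider}. Cohen and Shiga--Wolfart \cite{Cohen,SW} extended it to all abelian varieties by means of W\"ustholz's analytic subgroup theorem \cite{Wus}, which by now accounts for all \emph{linear} relations between periods of $1$-motives \cite{HW}. Two algebraic points on one leaf, however, give a \emph{quadratic} relation
$$
\omega_1\omega_2'-\omega_2\omega_1'=0
$$
between periods of eigendifferentials on two abelian varieties. It has the shape of the four exponentials problem. It becomes linear if $\omega_1'/\omega_1$ is assumed to be algebraic, which is the kind of hypothesis available in work on de Rham--Betti classes \cite{BC,Ji}. No such hypothesis is available here. Counting theorems for foliations \cite{Bin} concern points of bounded degree and height, and do not give finiteness. To our knowledge it was not known that a leaf has only finitely many algebraic points.

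We prove the prediction for every $F$. The proof stays on the moduli side: the auxiliary function is a modular form, and Hecke translates take the place of the multiples of a point in an algebraic group.

\subsection{The main theorem}

Write $\alpha\mapsto\alpha_i$ $(1\le i\le g)$ for the real embeddings of $F$, the first being the inclusion. Put $\fH^\pm:=\C\smallsetminus\R$. For $z\in(\fH^\pm)^g$, the torus $A_z:=\C^g/(\cO z+\cO)$ is an abelian variety with an action of $\cO$. We say that $z$ has \textbf{algebraic moduli} if $A_z$ has a model over $\Qb$. We say that $z$ is \textbf{CM} if $A_z$ has complex multiplication, or equivalently if $z$ is fixed by a non-scalar element of $\GL_2(F)$.

\begin{thmx}\label{thm:A}
Let $z,z'\in(\fH^\pm)^g$ have algebraic moduli, and assume that $z_1=z_1'$. Then either $z=z'$, or both points are CM and $z'_i\in\{z_i,\bar z_i\}$ for every $i$. In particular, each leaf of a tautological foliation on $\SL_2(\cO)\backslash\fH^g$ contains at most one algebraic point.
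\end{thmx}

Having algebraic moduli is preserved by $\GL_2(F)$, and by enlarging $F$ (each coordinate is then repeated). So the theorem also governs relations $z_1'=\gamma z_1$, where $\gamma$ is any invertible matrix with totally real algebraic entries.

\subsection{Application to non-arithmetic Fuchsian groups}

Let $\Delta\subset\SL_2(\R)$ be a lattice, with a model over $\Qb$ of the curve $C=\Delta\backslash\fH$. We say that $\Delta$ has a \textbf{modular embedding over $\Qb$} if the following hold for some $F$.
\begin{itemize}
\item $\Delta\subset\SL_2(F)$, and $\Delta\cap\SL_2(\cO)$ has finite index in $\Delta$.
\item There is a $\Delta$-equivariant holomorphic map $\varphi:\fH\to(\fH^\pm)^g$ with $\varphi_1(\tau)=\tau$, such that $\varphi(\tau)$ has algebraic moduli whenever $\tau$ lies above $C(\Qb)$.
\end{itemize}
Examples are $\SL_2(\Z)$ and, after a suitable conjugation, the triangle groups with a cusp \cite{CW} and the Veech groups of Teichm\"uller curves \cite{Mol,McM}. The algebraic independence of automorphic \emph{functions} for different groups is well understood \cite{CFN}. We obtain a counterpart for their \emph{values}.

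\begin{thmx}\label{thm:B}
Let $\Delta$ and $\Delta'$ have modular embeddings over $\Qb$, with quotient curves $C$ and $C'$. Assume that $\Delta$ is not arithmetic and that $\Delta\cap\Delta'$ has infinite index in $\Delta$. Then the image of $\fH$ in $C\times C'$ contains only finitely many algebraic points.
\end{thmx}

For instance, let $J_q$ be a Hauptmodul over $\Qb$ for the Hecke group generated by $\tau\mapsto-1/\tau$ and $\tau\mapsto\tau+2\cos(\pi/q)$, where $q=5$ or $q\ge7$. Then only finitely many of the pairs $(j(\tau),J_q(\tau))$ lie in $\Qb^2$.

\subsection{Application to periods of newforms}

Let $f$ be a newform of weight two and trivial character. Its periods $\Omega_f^+\in\R$ and $\Omega_f^-\in i\R$ are defined up to the Hecke field \cite{Shi}. Put $\tau_f:=\Omega_f^-/\Omega_f^+$. The isogeny class of the abelian variety of $f$ is described by the period ratios of all Galois conjugates of $f$ together. It turns out that one of them suffices.

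\begin{thmx}\label{thm:C}
Let $f,f'$ be such newforms, with $f$ not of CM type and $f'$ not a twist of $f$. Then $\tau_{f'}/\tau_f$ is not a totally real algebraic number. Consequently, if $\chi$ is an even and $\psi$ an odd Dirichlet character, and the four values below are nonzero, then
$$
\frac{L(f,\chi,1)\,L(f',\psi,1)}{L(f,\psi,1)\,L(f',\chi,1)}
$$
lies in no CM field. In particular it is irrational.
\end{thmx}

\subsection{Outline of the proof of Theorem \ref{thm:A}}

The pair $(z,z')$ is a point of the Shimura variety of the quadratic space $W=M_2(F)$. The hypothesis says that its first coordinate is orthogonal to a vector $w\in W$. We add a totally positive definite space $U$ of large dimension, and regard the pair as a point $x$ of the Shimura variety $X$ of $W\oplus U$. The rotations of $Fw\oplus U$ fix the first coordinate of $x$. Hence the rational ones produce many Hecke translates of $x$ on a single leaf of an algebraic foliation of $X$.

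The heights of Hecke translates grow only logarithmically with the level, a feature already exploited in the proof of the Mahler--Manin conjecture \cite{BDGP}. Their degrees grow polynomially, however, which defeats Liouville's inequality at a single place. The space $U$ repairs this. We construct finite sets $X_j$ of Hecke translates of $x$, of level about $N=\ell^{j/4}$ for an auxiliary prime $\ell$, with the following property.

\smallskip
\noindent$(*)$\quad For each point of $X_{j+1}$, a \emph{positive proportion} of its Galois conjugates lie on pieces of leaves in which the conjugates of $X_j$ are $N^{-\delta}$-dense.
\smallskip

\noindent Siegel's lemma gives a modular form that vanishes to high order along the foliation on $X_{j_0}$. By $(*)$, a Schwarz lemma and the product formula, it vanishes on $X_{j_0+1}$, and then on all later $X_j$. This contradicts the equidistribution of Hecke points. No zero estimate is needed. The extrapolation scheme is Baker's, and the lattice bookkeeping is the gluing along discriminant groups familiar from \cite{Nik}. The main work is the proof of $(*)$.

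\subsection{A remark on what is not proved}

The period conjecture also predicts the analogous statement for relations $z_1'=\gamma z_1$ with arbitrary $\gamma\in\GL_2(\Qb)$. We do not reach this, because $X$ exists only over totally real fields. For the same reason Theorem \ref{thm:C} stops short of transcendence. We do not treat quaternion algebras ramified at a real place.

\subsection{A guide for the reader, and notation}

Section \ref{sec:prelim} collects four independent lemmas. Section \ref{sec:Hecke} constructs the sets $X_j$, and Section \ref{sec:lower} proves $(*)$. Theorem \ref{thm:A} is proved in Section \ref{sec:proof}, and the applications in Section \ref{sec:apps}.

We take $\Qb\subset\C$. For a quadratic form $Q$, the bilinear form is normalized by $\la v,v\ra=Q(v)$. On $F^n$, $Q$ is the sum of squares and $\|\cdot\|$ is the maximum over all coordinates and real embeddings. A star denotes the dual of a lattice with respect to $\la\,,\ra$. The absolute logarithmic height on projective space is $\hgt$. We often use that a submodule of a finite $\cO$-module with $n$ generators again has $n$ generators.

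\section{Preliminaries in analysis and arithmetic}\label{sec:prelim}

\subsection{A Schwarz lemma}

Lemmas of the following kind are due to Moreau \cite{Mor}. The weak form that we need has a short proof.

\begin{lemma}\label{lem:Schwarz}
Let $\phi$ be holomorphic near the polydisc $\{|t_i|\le2\}\subset\C^n$ and bounded there by $B$. Let $T>0$ and $0<\eta\le36^{-2}$. Suppose that every point of $[-1,1]^n$ is within $\eta$, in the maximum norm, of a point of $[-1,1]^n$ at which $\phi$ vanishes to order at least $T$. Then $|\phi(0)|\le B\exp(-T/(30\sqrt\eta))$.
\end{lemma}

\begin{proof}
We may assume $\phi\ne0$. The periodic function $\psi(\theta):=\phi(\sin\theta_1,\dots,\sin\theta_n)$ is bounded by $B$ for $|\mathrm{Im}\,\theta_i|\le1$. By the three lines theorem,
$$
\mu(y):=\log\sup\{|\psi(\theta)|:|\mathrm{Im}\,\theta_i|\le y\text{ for all }i\}
$$
is a convex increasing function on $[0,1]$. Put $\epsilon:=3\sqrt\eta\le1/12$. Every real point is within $\epsilon$ of a real zero of $\psi$ of order at least $T$. So every $\theta$ with $|\mathrm{Im}\,\theta_i|\le\epsilon$ is within $2\epsilon$ of such a zero. The usual Schwarz lemma on the polydisc of radius $6\epsilon$ around that zero gives $\mu(\epsilon)\le\mu(6\epsilon)-T\log3$. By convexity, $\mu(1)-\mu(6\epsilon)\ge(1-6\epsilon)T/(5\epsilon)\ge T/(10\epsilon)$.
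\end{proof}

\subsection{Sums of squares in a sublattice}

\begin{lemma}\label{lem:squares}
There are integers $m\ge10$ and $d\ge1$, depending only on $F$, such that the following holds for all large integers $N$. Let $P\subset\cO^m$ be a submodule such that $\cO^m/P$ is killed by $N^3$ and generated by five elements. Let $P^{\mathrm{sh}}$ be the submodule generated by the $p\in P$ with $\|p\|\le N^{1/2}$. Then every $t\in d\cO$ whose conjugates are all $\ge N$ is a value of $Q$ on $P^{\mathrm{sh}}$.
\end{lemma}

\begin{proof}
A totally positive definite lattice of rank five represents every sufficiently large integer that it represents locally \cite{HKK}. Hence there is an integer $d_0\ge1$ such that $d_0x$ is a sum of five squares in $\cO$ for every totally positive $x\in\cO$. Put
$$
d:=2d_0,\qquad\epsilon:=1/(10g),\qquad c:=1500g^2,\qquad n:=2(c+50)+1,\qquad m:=10n.
$$
For $p\in\cO^n$, let $p^{(1)},\dots,p^{(10)}$ be its copies in the ten blocks of $\cO^m$. Let $P_0$ consist of the $p$ all of whose copies lie in $P$. Then $\cO^n/P_0$ has $50$ generators and order at most $N^{150g}$.

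The successive minima of the $\Z$-lattice $P_0$ are $\ge1$, and their product is $\ll N^{150g}$. So at most $c$ of them exceed $N^\epsilon$. Let $P_1$ be the intersection of $P_0$ with the $F$-span of its vectors of norm $\le N^\epsilon$. It has covering radius $\ll N^\epsilon$ in its real span, and $P_0/P_1$ is torsion free of rank $\le c$. Therefore, for every prime $\fq$, the image of $P_1$ in $(\cO/\fq)^n$ has dimension at least $n-c-50>n/2$. So there are $p_1,p_2\in P_1$ with $\la p_1,p_2\ra\notin\fq$. One of $p_1,p_2,p_1+p_2$ then satisfies $v_\fq(Q(\cdot))\le v_\fq(2)$.

Choose $p\in P_1$ with $0<\|p\|\le N^\epsilon$, and put $b:=Q(p)$. By the Chinese remainder theorem there is a nonzero $p'\in P_1$ such that $b':=Q(p')$ satisfies $v_\fq(b')\le v_\fq(2)$ for all $\fq\mid b$. This condition depends only on $p'$ modulo $2\Nm(b)P_1$, so we can take $\|p'\|\ll N^{(2g+1)\epsilon}$. In particular all copies of $p$ and $p'$ lie in $P^{\mathrm{sh}}$.

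Since $2\in b\cO+b'\cO$, we can write $t/d_0=bx+b'x'$ with $x,x'\in\cO$. Changing $x'$ modulo $\Nm(b)\cO$, we make it totally positive with $\|x'\|\ll\Nm(b)$. Then $\|b'x'\|\ll N^{(6g+2)\epsilon}=o(N)$, so $x$ is totally positive too. Write $d_0x=\sum_{s=1}^5c_s^2$ and $d_0x'=\sum_{s=1}^5c_s'^2$. The vector $\sum_s(c_sp^{(s)}+c'_sp'^{(5+s)})$ represents $t$.
\end{proof}

\subsection{Two inputs on abelian varieties}

Both statements are well known; compare \cite{SW} and \cite{Rib76}.

\begin{lemma}\label{lem:CM}
If $z$ has algebraic moduli and $z_1\in\Qb$, then $z$ is CM.
\end{lemma}

\begin{proof}
The variety $A_z$ is isogenous to a power of a simple $B/\Qb$. The eigendifferential of $A_z$ for the first embedding can be scaled to be defined over $\Qb$, and its periods span a line over $\Qb$. So $B$ has a nonzero holomorphic differential over $\Qb$ with the same property. By W\"ustholz's theorem \cite{Wus,SW}, the periods of such a differential along a basis of $H_1(B,\Q)$ over $\mathrm{End}(B)\otimes\Q$ are linearly independent over $\Qb$. Hence this basis has one element, and $B$ has complex multiplication.
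\end{proof}

\begin{lemma}\label{lem:Galois}
Let $z,z'$ have algebraic moduli. Assume that neither is CM and that $z'\notin\GL_2(F)z$. Let $\lambda$ be a prime of $F$ with $F_\lambda=\Q_\ell$. Then the Lie algebra of the Galois image on the $\lambda$-adic Tate module of $A_z\times A_{z'}$ contains $\mathfrak{sl}_2\times\mathfrak{sl}_2$.
\end{lemma}

\begin{proof}
The $F$-linear endomorphism algebra of each factor is $F$, and there is no $F$-linear isogeny between the factors. By Faltings \cite{Fal}, the Lie algebra is reductive, and the two Tate modules are absolutely irreducible and non-isomorphic modules for it. Its derived algebra therefore surjects onto each $\mathfrak{sl}_2$. Its center acts on both modules by the same scalars, since both determinants are cyclotomic. If the derived algebra were the graph of an automorphism of $\mathfrak{sl}_2$, the two modules would be isomorphic. Goursat's lemma concludes the proof.
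\end{proof}

\section{Hecke orbits on an orthogonal Shimura variety}\label{sec:Hecke}

\subsection{Setup}\label{sub:setup}

The heart of Theorem \ref{thm:A} is the following statement.

\begin{theorem}\label{thm:core}
Let $z,z'\in\fH^g$ have algebraic moduli. Assume that neither is CM and that $z'\notin\GL_2(F)z$. Then $z_1'\notin\GL_2(F)z_1$.
\end{theorem}

Until the end of \S\ref{sub:extrapolation} we suppose instead that $z_1'=wz_1$, with $w\in M_2(\cO)$ invertible over $F$. Take $m$ and $d$ from Lemma \ref{lem:squares}. Define quadratic spaces over $F$ by
$$
W:=(M_2(F),\det),\qquad U:=F^m,\qquad V:=W\oplus U,\qquad E:=Fw\oplus U.
$$
The space $V$ has signature $(m+2,2)$ at every real place. So $G:=\mathrm{Res}_{F/\Q}\SO(V)$ is part of a Shimura datum. A connected component of its domain is $\cD=\prod_i\cD_i$, where $\cD_i$ is a component of
$$
\{[\xi]\in\mathbb P(V\otimes_{F,i}\C):Q(\xi)=0,\ \la\xi,\bar\xi\ra<0\}.
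$$
The group of pairs $(h,h')\in\GL_2(F)^2$ with equal rational determinants acts on $W$ by $y\mapsto h'yh^{-1}$, and trivially on $U$. This is a morphism of Shimura data. It sends $(z,z')$ to the point $\xi=([\xi_i])_i$, which we may assume to lie in $\cD$, where
$$
\xi_i=\begin{pmatrix}z_i'&-z_iz_i'\\1&-z_i\end{pmatrix}.
$$
We have $2\la\xi_i,\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)\ra=z_i'(cz_i+e)-(az_i+b)$. Our supposition therefore reads
\begin{equation}\label{eq:orth}
\la\xi_1,w\ra=0.
\end{equation}

Fix a neat compact open subgroup $K=\prod_\fq K_\fq$ of $G(\A_f)$. Fix an odd prime $\ell$ that splits completely in $F$, does not divide $\Nm(Q(w))$, and is such that $K_\ell$ is the stabilizer of the self-dual lattice
$$
L_0:=M_2(\cO_\ell)\oplus\cO_\ell^m\subset V_\ell.
$$
Here $\cO_\ell=\cO\otimes\Z_\ell$ and $V_\ell=V\otimes\Q_\ell$. Let $X$ be the component of $\mathrm{Sh}_K(G)$ that contains $x:=[\xi,1]$. By the functoriality of canonical models \cite{Del}, $x$ is an algebraic point. Embed the Baily--Borel compactification $X^*$ in a projective space over $\Qb$ by a power $\cO(1)$ of the canonical bundle of $X$.

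Let $\cF$ be the foliation of $X$ whose leaves are the images of the fibers of $\cD\to\cD_1$. Its rank is less than $\dim X$. It is algebraic and defined over $\Qb$, being an automorphic subbundle of the tangent bundle \cite[Ch.~III]{Mil}. Concretely, a finite \'etale cover of $X$ carries the Kuga--Satake abelian scheme with its action of $F$, and $\cF$ is the kernel of the first eigencomponent of the Kodaira--Spencer map.

Fix a number field $k$ over which all of these objects are defined, and put $\cG:=\mathrm{Gal}(\Qb/k)$, with its Haar probability measure. From now on, constants may depend on the data fixed in this section, but not on the variables $j$, $L$, $\sigma$ and $D$ below.

\subsection{Hecke points and their conjugates}

Let $\cL$ be the orbit of $L_0$ under $\Spin(V_\ell)$. For $L=hL_0\in\cL$, define
$$
\pi_L:\cD\to X(\C),\quad\zeta\mapsto[\zeta,h],\qquad\qquad x_L:=\pi_L(\xi)\in X(\Qb).
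$$
The image lies in $X$ by strong approximation. The map $\pi_L$ is a covering, and it sends fibers of $\cD\to\cD_1$ to leaves of $\cF$.

The group $\cG$ acts on $W\otimes\A_f$, viewed as the space of $F$-linear maps between the adelic Tate modules of $A_z$ and $A_{z'}$. We let it act trivially on $U$, and enlarge $k$ so that it acts through $K$. Hecke operators commute with the Galois action on the canonical model, so
\begin{equation}\label{eq:conj}
\sigma(x_L)=x_{\sigma L},\qquad\sigma\in\cG.
\end{equation}
Let $\Gamma_E\subset\Spin(E)(F)$ and $\Gamma_U\subset\Spin(U)(F)$ be the subgroups of elements that map into $K_\fq$ for all $\fq\nmid\ell$. From the definition of $\mathrm{Sh}_K(G)$ as a double quotient,
\begin{equation}\label{eq:move}
x_{\gamma^{-1}L}=\pi_L(\gamma\xi),\qquad\gamma\in\Gamma_E.
\end{equation}
In particular $x_L$ depends only on the $\Gamma_U$-orbit of $L$.

\begin{lemma}\label{lem:spread}
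Let $\lambda\mid\ell$, $0\ne y\in W_\lambda$ and $\alpha\in F_\lambda$. The set of $\sigma\in\cG$ with $\la\sigma y,w\ra\in\alpha+\cO_\lambda$ has measure $\ll\|y\|_\lambda^{-1/2}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Galois}, $\cG$ has open image in $\SO(W_\lambda)$. So the distribution of $\sigma^{-1}w$ is bounded by a multiple of the invariant measure on $w\SL_2(\Z_\ell)$. It suffices to show that, for a primitive linear form $\nu$ on $M_2(\Z_\ell)$, the $h\in\SL_2(\Z_\ell)$ with $\nu(h)$ in a given class modulo $\ell^s$ have measure $\ll\ell^{-s/2}$.

By symmetry we may assume that $\nu$ is primitive on the second column. Then $\nu(h\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right))=\nu(h)+t\nu'(h)$, where $\nu'$ is a primitive form in the first column of $h$. The $h$ with $|\nu'(h)|_\ell\le\ell^{-s/2}$ have measure $\ll\ell^{-s/2}$. For any other $h$, the congruence confines $t\in\Z_\ell$ to a set of measure at most $\ell^{-s/2}$.
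\end{proof}

The bundles $\pi_L^*\cO(1)$ are all canonically identified with one power of the canonical bundle of $\cD$. Let $|\cdot|_L$ be the metric on it obtained by pulling back the Fubini--Study metric along $\pi_L$.

\begin{lemma}\label{lem:height}
Let $L\in\cL$ with $L\subset\ell^{-n}L_0$ and $n\ge1$. Then $\hgt(x_L)\ll n$, and $\big|\log(|\cdot|_L/|\cdot|_{L_0})\big|\ll n$ on $\cD$.
\end{lemma}

\begin{proof}
An element $h\in\Spin(V_\ell)$ defines a finite \'etale correspondence $X\leftarrow X_h\to X$ over $\Qb$. Both maps extend to the Baily--Borel compactifications. The two pullbacks of $\cO(1)$ are canonically isomorphic on $X_h$, hence on the normal variety $X_h^*$, whose boundary has codimension at least two. As $X_h^*$ is projective, the two heights differ by $O(1)$, and so do the logarithms of the two metrics. By the Cartan decomposition, $L$ is joined to $L_0$ by $O(n)$ correspondences from a fixed finite set.
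\end{proof}

\subsection{The sets $X_j$}

By Lemma \ref{lem:spread}, the $\sigma$ for which $\sigma w$ lies in a given hyperplane of some $W_\lambda$ form a null set. So there are $\sigma_0,\dots,\sigma_3\in\cG$ such that the vectors $w_s:=\sigma_sw$ form a basis of $W_\ell$ over $F\otimes\Q_\ell$. Let $w_s^*$ be the dual basis. For $j\ge0$ define
$$
\Lambda_j:=\bigoplus_{s=0}^3\ell^{\lfloor(j+s)/4\rfloor}\cO_\ell\,w_s^*,\qquad
\Sigma_j:=\{L\in\cL:L\cap W_\ell=\Lambda_j\},\qquad
X_j:=\{x_L:L\in\Sigma_j\}.
$$
The group $\Gamma_U$ preserves each $\Sigma_j$. Let $\cG^0\subset\cG$ be the open subgroup that stabilizes all the $\Lambda_j$. We always take $j$ large, and we write
$$
N:=\ell^{\lfloor j/4\rfloor}.
$$

\begin{lemma}\label{lem:reduced}
There is an integer $c\ge0$ such that every $\Gamma_U$-orbit in $\Sigma_j\cup\Sigma_{j+1}$ contains a lattice $L$ with the following properties.
\begin{enumerate}
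\item $N\ell^cL_0\subset L\subset(N\ell^c)^{-1}L_0$.
\item The quotient of $\cO_\ell^m$ by $\{p\in\cO_\ell^m:\ell^cp\in L\}$ is generated by four elements.
\end{enumerate}
\end{lemma}

We call such an $L$ \textbf{reduced}. Properties (1) and (2) pass from $L$ to $\sigma L$ for every $\sigma\in\cG$.

\begin{proof}
Put $L_W:=L\cap W_\ell$ and $L_U:=L\cap U_\ell$. Since $L$ is self-dual, its projections to $W_\ell$ and $U_\ell$ are $L_W^*$ and $L_U^*$, and
$$
L_U^*/L_U\simeq L/(L_W\oplus L_U)\simeq L_W^*/L_W.
$$
This module has four generators and is killed by $(N\ell^{c_0})^2$ for a constant $c_0$. Hence $L_U+N\ell^{c_0}L_U^*$ is an integral lattice. It lies in a maximal integral lattice $L_1$ of $U_\ell$. The lattice $L_1$ is self-dual, because all maximal lattices are isometric \cite[91:2]{OM}.

As $U$ is definite, $\Gamma_U$ is cocompact in $\Spin(U_\ell)$, and so it has finitely many orbits on self-dual lattices. After translating, we may thus assume that $L_1$ belongs to a fixed finite set. For $c$ large we get $L\subset L_W^*\oplus L_U^*\subset(N\ell^c)^{-1}L_0$, and (1) follows by duality. Multiplication by $\ell^c$ embeds the quotient in (2) into $L_1/L_U\subset L_U^*/L_U$.
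\end{proof}

\begin{proposition}\label{prop:dense}
For every $j_0$, the union of the $X_j$ with $j\ge j_0$ is Zariski dense in $X$.
\end{proposition}

\begin{proof}
Choose a linear map $\beta:W_\ell\to U_\ell$ with $Q(\beta y)=-Q(y)$. The vectors $e_s:=w_s+\beta w_s$ and $f_s:=\frac12(w_s^*-\beta w_s^*)$ span four mutually orthogonal hyperbolic planes, with $\la e_s,f_s\ra=1$. By Witt cancellation, their orthogonal complement contains a self-dual lattice $R$. Put
$$
L^{(a)}:=R\oplus\bigoplus_s\big(\ell^{-a}\cO_\ell\,e_s\oplus\ell^a\cO_\ell\,f_s\big).
$$
At each $\lambda\mid\ell$ the self-dual lattices form two orbits under the spin group, and modifying $R$ in a hyperbolic plane exchanges them. So we can arrange that $L^{(0)}\in\cL$. Then $L^{(a)}\in\cL$ for all $a$, since the diagonal map carrying $L^{(0)}$ to $L^{(a)}$ has spinor norm $\ell^{4a}$.

Let $\tilde K_\ell$ be the stabilizer of $L_0$ in $\Spin(V_\ell)$. For $\kappa\in\tilde K_\ell$ near $1$, the space $\kappa^{-1}W_\ell$ has a unique basis $b_s(\kappa)$ with $\la b_s(\kappa),e_t\ra=\delta_{st}$. It depends continuously on $\kappa$, and $b_s(1)=w_s^*$. For all large $a$, uniformly in such $\kappa$, the vectors $\ell^ab_s(\kappa)$ form a basis of $L^{(a)}\cap\kappa^{-1}W_\ell$. Hence $\kappa L^{(a)}\in\Sigma_{4a}$ for all large $a$ and all $\kappa$ in a fixed open subgroup of $\tilde K_\ell$.

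On the other hand, the points $x_{\kappa L^{(a)}}$, as $\kappa$ runs over $\tilde K_\ell$, are the images of $x$ under a Hecke correspondence whose degree tends to infinity with $a$. The group $\mathrm{Res}_{F/\Q}\Spin(V)$ is simply connected, almost $\Q$-simple and noncompact at infinity. So these points equidistribute for the invariant measure on $X(\C)$ \cite{COU,EO}. A proper closed subvariety has measure zero, and therefore cannot contain a fixed positive proportion of them.
\end{proof}

\section{Lowering the level along a leaf}\label{sec:lower}

\subsection{Statement}

Let $u=(u_i)_i\in E\otimes_\Q\C$ satisfy $Q(u)=Q(w)$ and be close to $w$. Define $\xi(u)\in\cD$ by
$$
\xi(u)_i:=\Big[\xi_i+\frac{\la\xi_i,w\ra}{Q(w)_i}\,(u_i-w)\Big].
$$
If $u=\gamma w$ with $\gamma\in\Spin(E)(F)$, then $\xi(u)=\gamma\xi$. By \eqref{eq:orth}, the first coordinate of $\xi(u)$ is constant. This is the only use of our supposition.

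Fix a small $\rho>0$. For $t=(t_i)_i\in(\C^m)^g$ near the polydisc of radius $2$, put
$$
u(t)_i:=\big(1-\rho^2Q(t_i)/Q(w)_i\big)^{1/2}w+\rho\,t_i,\qquad\zeta(t):=\xi(u(t)).
$$
For each $L\in\cL$, the holomorphic map $\pi_L\circ\zeta$ sends $0$ to $x_L$, and its image lies in a leaf of $\cF$. The following is the precise form of $(*)$.

\begin{proposition}\label{prop:lower}
There are $\delta>0$ and $\mu_0>0$ such that the following holds for all large $j$. Let $L\in\Sigma_{j+1}$ be reduced. Then for all $\sigma$ in a subset of $\cG$ of measure at least $\mu_0$, every point of $[-1,1]^{gm}$ is within $N^{-\delta}$ of a point $t\in[-1,1]^{gm}$ with
$$
\pi_{\sigma L}(\zeta(t))\in\sigma(X_j).
$$
\end{proposition}

\subsection{Two lemmas on the space $E$}

Put $E_\cO:=\cO w\oplus\cO^m$, and use this basis to define $\|\cdot\|$ on $E\otimes_\Q\R$.

\begin{lemma}\label{lem:rotation}
There is an integer $n_0$ prime to $\ell$ with the following property. Let $u\in E_\cO[1/\ell]$ satisfy $Q(u)=Q(w)$ and $u\equiv w \pmod{n_0}$, and let $\|u-w\|$ be small enough. Then $u=\gamma w$ for some $\gamma\in\Gamma_E$.
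\end{lemma}

\begin{proof}
For almost all $\fq$, the integral spin group of $E_\cO\otimes\cO_\fq$ is transitive on the integral vectors of norm $Q(w)$, by Lang's theorem and Hensel's lemma. At the remaining primes the orbit map is open. So for suitable $n_0$ and each $\fq\nmid\ell$, we have $u=\kappa_\fq w$ with $\kappa_\fq\in\Spin(E_\fq)$ mapping into $K_\fq$.

By Witt's theorem, $u=hw$ with $h\in\SO(E)(F)$. At each real place, $h$ is the product of an element near $1$ and a rotation of $U$. So its spinor norm is totally positive. Every totally positive class is a spinor norm from $\SO(U)(F)$, and hence we may take $h\in\Spin(E)(F)$. The elements $h^{-1}\kappa_\fq$ lie in $\Spin(U_\fq)$. Since $U$ is isotropic at $\ell$, strong approximation provides $h'\in\Spin(U)(F)$ close to $(h^{-1}\kappa_\fq)_{\fq\nmid\ell}$. Take $\gamma:=hh'$.
\end{proof}

For a reduced $L\in\Sigma_{j+1}$ and $\sigma\in\cG$, let $M_\sigma\subset E$ be the integral $\cO$-lattice that equals $\sigma L\cap E_\ell$ at $\ell$ and $E_\cO$ away from $\ell$. It contains $N\ell^cE_\cO$, so its covering radius is $\ll N$. For most $\sigma$ we can save a power of $N$. Put $\delta_0:=1/(5g(m+1))$.

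\begin{lemma}\label{lem:covering}
Outside a set of $\sigma\in\cG$ of measure $\ll N^{-1/20}$, the covering radius of $M_\sigma$ is $\ll N^{1-\delta_0}$.
\end{lemma}

\begin{proof}
By Mahler's transference theorem, it suffices to bound the measure of the $\sigma$ for which $M_\sigma^*$ contains a vector $\eta\ne0$ with $\|\eta\|\le N^{\delta_0-1}$. Such a vector is determined by $\alpha:=\la\eta,w\ra$ and its component $\eta_U\in U$. Since $N\ell^cE_\cO\subset M_\sigma$, the vector $N\ell^c(\alpha,\eta_U)$ lies in $\cO^{m+1}$. So there are $\ll N^{\delta_0g(m+1)}=N^{1/5}$ candidates for $\eta$, and the list of them does not depend on $\sigma$.

Fix a candidate $\eta$. At $\ell$, the lattice $M_\sigma^*$ is the projection of $\sigma L$ to $E_\ell$. Thus $\eta\in M_\sigma^*$ implies that there is $y\in W_\ell$ with $y+\eta_U\in L$ and $\la\sigma y,w\ra=\alpha$. The first condition determines $y$ modulo $\Lambda_{j+1}\subset M_2(\cO_\ell)$. Fix one solution $y_0$ of it. Then
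\begin{equation}\label{eq:cong}
\la\sigma y_0,w\ra\in\alpha+\cO_\ell.
\end{equation}
If $\eta_U=0$, we can take $y_0=0$. Then $\alpha\in\cO$ and $\|\alpha\|<1$, which forces $\eta=0$.

So $\eta_U\ne0$. Then $Q(\eta_U)$ is a nonzero element of $\cO[1/\ell]$ whose conjugates are $\ll N^{2\delta_0-2}$. By the product formula, $|Q(\eta_U)|_\lambda\ge N$ for some $\lambda\mid\ell$. As $Q(y_0)+Q(\eta_U)\in\cO_\ell$, we get $\|y_0\|_\lambda\ge N^{1/2}$. By Lemma \ref{lem:spread}, condition \eqref{eq:cong} holds on a set of measure $\ll N^{-1/4}$. Summing over the candidates gives the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}

In passing from $\Lambda_j$ to $\Lambda_{j+1}$, exactly one basis vector, say $Nw_r^*$, is multiplied by $\ell$. Take $\sigma$ in the coset $\sigma_r^{-1}\cG^0$ and outside the exceptional set of Lemma \ref{lem:covering}. For large $j$, such $\sigma$ have measure at least $\mu_0:=\frac12[\cG:\cG^0]^{-1}$. Write $L':=\sigma L$ and $M:=M_\sigma$. Applying $\sigma_r^{-1}$ to the basis of $\Lambda_j$, we find
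$$
\sigma\Lambda_j=\cO_\ell\,y\oplus Y,\qquad L'\cap W_\ell=\sigma\Lambda_{j+1}=\ell\cO_\ell\,y\oplus Y,\qquad y=\frac{Nw}{Q(w)}+y'.
$$
Here $Y$ is a lattice in $E_\ell^\perp$, which is the orthogonal complement of $w$ in $W_\ell$, and $y'\in E_\ell^\perp$. We look for a rotation of $E$ that carries $y$ into $L'$.

\smallskip
\emph{Step 1: a solution at $\ell$.} The lattice $Y$ is a direct summand of the self-dual lattice $L'$. So there is $y_1\in L'$ with $\la y_1,\cdot\ra=\la y,\cdot\ra$ on $Y$. The orthogonal complement of $Y+\cO_\ell y_1$ in $L'$ has a unimodular part of rank at least $m-4$. It therefore contains isotropic vectors $e,f$ with $\la e,f\ra=1$. Put $y_2:=y_1+e+\beta f$, with $\beta\in\cO_\ell$ chosen so that $Q(y_2)=Q(y)$.

Pairing with $f$ shows that $\cO_\ell y_2\oplus Y$ is a direct summand of $L'$. Moreover $y_2-y'$ is orthogonal to $Y$, so it lies in $E_\ell$. The vector $v_\ell:=Q(w)(y_2-y')$ satisfies
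$$
Q(v_\ell)=N^2Q(w),\qquad\la v_\ell,L'\cap E_\ell\ra\subset\cO_\ell.
$$
Let $\hat v\in E\otimes\A_f$ be $v_\ell$ at $\ell$ and $Nw$ elsewhere, and let $\hat M$ be the completion of $M$.

\smallskip
\emph{Step 2: an approximate global solution.} Let $t_0\in[-1,1]^{gm}$. Put $q:=n_0\ell^{c+1}$. Let $v_\infty\in E\otimes_\Q\R$ have components
$$
N\big(1-\varepsilon_iN^{-\delta_0/2}\big)\,u(t_0)_i,
$$
where $\varepsilon_i$ is the sign of $Q(w)_i$. The set $E\cap(\hat v+dq^2\hat M)$ is a coset of $dq^2M$. By Lemma \ref{lem:covering}, it contains a vector $v'$ with $\|v'-v_\infty\|\ll N^{1-\delta_0}$. Then $\la v',M\ra\subset\cO$, and
$$
\vartheta:=q^{-2}\big(N^2Q(w)-Q(v')\big)\in d\cO.
$$
By the choice of the signs, all conjugates of $\vartheta$ are positive and $\asymp N^{2-\delta_0/2}$.

\smallskip
\emph{Step 3: correcting the norm.} For $p\in\cO^m$ we have $N\ell^cp\in M$, and hence $N\ell^c\la p,v'\ra\in\cO$. Let
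$$
P:=\{p\in\cO^m:\ \ell^cp\in M,\ \ N\ell^c\la p,v'\ra\in N^3\cO\}.
$$
By Lemma \ref{lem:reduced}, $\cO^m/P$ is killed by $N^3$ and has five generators. If $p\in P$ and $\|p\|\le N^{1/2}$, then $N\ell^c\la p,v'\ra$ is divisible by $N^3$ and has size $\ll N^{5/2}$, so it vanishes. Thus $P^{\mathrm{sh}}$ is orthogonal to $v'$. Lemma \ref{lem:squares} gives $p\in P^{\mathrm{sh}}$ with $Q(p)=\vartheta$, and $\|p\|\ll N^{1-\delta_0/4}$ because $U$ is definite. The vector $v:=v'+qp$ then satisfies
$$
Q(v)=N^2Q(w),\qquad v\in\hat v+n_0\ell\hat M,\qquad\|v-Nu(t_0)\|\ll N^{1-\delta_0/4}.
$$

\smallskip
\emph{Step 4: conclusion.} We have $v/N=u(t)$ for a real $t$ within $O(N^{-\delta_0/4})$ of $t_0$. Since $\rho$ is small, Lemma \ref{lem:rotation} gives $\gamma\in\Gamma_E$ with $\gamma w=v/N$. This $\gamma$ fixes $Y$ and $y'$, and
$$
\gamma y=\frac{v}{Q(w)}+y'\in y_2+\ell L'.
$$
Hence $\gamma\sigma\Lambda_j$ is a direct summand of $L'$. In other words $\gamma^{-1}L'\cap W_\ell=\sigma\Lambda_j$, that is, $\gamma^{-1}L'\in\sigma\Sigma_j$. By \eqref{eq:move} and \eqref{eq:conj},
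$$
\pi_{L'}(\zeta(t))=\pi_{L'}(\gamma\xi)=x_{\gamma^{-1}L'}\in\sigma(X_j).
$$
Take $\delta:=\delta_0/5$. If we first multiply $t_0$ by $1-\frac12N^{-\delta}$, then $t$ also lies in $[-1,1]^{gm}$. \qed

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The auxiliary modular form}

Let $R$ be the homogeneous coordinate ring of $X^*$ over $k$. Pull $\cF$ back to the punctured cone over $X$. The derivations of $R$ tangent to this foliation form a finitely generated graded module. So there are finitely many homogeneous derivations that span the foliation at every point of that cone. After scaling, they lift to homogeneous derivations $\partial_1,\dots,\partial_s$ of the polynomial ring over $\cO_k$. For a word $I$, let $\partial_I$ be the corresponding composite.

Let $\Phi$ be a homogeneous polynomial and $T\ge0$ a real number. We say that $\Phi$ \textbf{vanishes to order $>T$} at $y\in X(\C)$ if $(\partial_I\Phi)(y)=0$ for all words of length $|I|\le T$. Equivalently, the restriction of $\Phi$ to the local leaf through $y$ vanishes to order $>T$ at $y$. This imposes at most $(T+1)^{\mathrm{rk}\,\cF}$ independent linear conditions.

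Fix a large integer $j_0$. Put $D:=\lceil e^{C_0j_0}\rceil$ for a large constant $C_0$, and $T_j:=D/j$.

\begin{lemma}\label{lem:Siegel}
There is a homogeneous polynomial $\Phi$ of degree $D$, with coefficients in $\Z$ of size $e^{O(Dj_0)}$, which does not vanish identically on $X$ and vanishes to order $>T_{j_0}$ at every point of $X_{j_0}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:reduced}(1), the set $X_{j_0}$ has $e^{O(j_0)}$ points. By \eqref{eq:conj}, they are all defined over one field $k'\supset k$ of degree $e^{O(j_0)}$. By Lemma \ref{lem:height}, their heights are $O(j_0)$.

Take as unknowns the coefficients of a set of monomials that form a basis of $R_D$. There are $\gg D^{\dim X}$ of them. Among the equations $(\partial_I\Phi)(y)=0$ we need to keep only $e^{O(j_0)}D^{\dim X-1}$, and each has height $O(D\log D+Dj_0)$. For $C_0$ large, the number of unknowns exceeds $2[k':\Q]$ times the number of equations. Siegel's lemma \cite[Thm.~2.9.19]{BG} then gives a nonzero solution in integers, whose height is at most a constant times the largest height of an equation plus the logarithm of the number of unknowns.
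\end{proof}

\subsection{Extrapolation}\label{sub:extrapolation}

\begin{proposition}\label{prop:extra}
If $j_0$ is large enough, then $\Phi$ vanishes to order $>T_j$ on $X_j$ for every $j\ge j_0$.
\end{proposition}

\begin{proof}
Assume the statement for $j$. Since $\Phi$ and the $\partial_i$ are defined over $k$, it also holds on $\sigma(X_j)$ for every $\sigma\in\cG$. Let $L\in\Sigma_{j+1}$ be reduced, let $|I|\le T_{j+1}$, and put $\Psi:=\partial_I\Phi$. We must show that $\Psi(x_L)=0$.

The polynomial $\Psi$ has degree $D'\ll D$. Its coefficients lie in $\cO_k$, and their conjugates have size $e^{O(Dj)}$ because $\log D\ll j$. It vanishes on each $\sigma(X_j)$ to order greater than $T_j-T_{j+1}=D/(j(j+1))$.

Let $\sigma$ be as in Proposition \ref{prop:lower}. Trivialize $\zeta^*\pi_{\sigma L}^*\cO(1)$ by a nowhere vanishing holomorphic section, chosen independently of $\sigma L$. Then $\Psi$ pulls back to a holomorphic function $\phi(t)$. Write $|\Psi(y)|$ for the Fubini--Study norm. By Lemma \ref{lem:height}, we have $|\phi|\le e^{O(Dj)}$ on the polydisc of radius $2$, and $|\Psi(\sigma x_L)|\le e^{O(Dj)}|\phi(0)|$.

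The map $\pi_{\sigma L}\circ\zeta$ takes values in a leaf. So $\phi$ vanishes to order at least $D/(j(j+1))$ at each point $t$ provided by Proposition \ref{prop:lower}. Lemma \ref{lem:Schwarz} yields
\begin{equation}\label{eq:small}
\log|\Psi(\sigma x_L)|\le O(Dj)-\frac{DN^{\delta/2}}{30j(j+1)}.
\end{equation}

Suppose that $\Psi(x_L)\ne0$, and let $k''/k$ be a finite Galois extension over which $x_L$ is defined. The coefficients of $\Psi$ are integral, so the product formula gives
$$
\frac1{[k'':\Q]}\sum_{\iota:k''\hookrightarrow\C}\log|(\iota\Psi)(\iota x_L)|\ \ge\ -D'\,\hgt(x_L)-O(D)\ \ge\ -O(Dj).
$$
Every term of the sum is at most $O(Dj)$. A proportion at least $\mu_0/[k:\Q]$ of the terms satisfy \eqref{eq:small}. Hence $N^{\delta/2}\ll j^3$, with a constant independent of $j_0$. As $N=\ell^{\lfloor j/4\rfloor}$, this is false for all $j\ge j_0$ once $j_0$ is large.
\end{proof}

By Propositions \ref{prop:extra} and \ref{prop:dense}, $\Phi$ vanishes on all of $X$. This contradicts Lemma \ref{lem:Siegel}, and Theorem \ref{thm:core} is proved.

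\subsection{Completion of the proof of Theorem \ref{thm:A}}

Suppose first that $z_1$ is transcendental. Then neither $z$ nor $z'$ is CM. Multiplication by suitable elements of $F^\times$ moves both points into $\fH^g$. So Theorem \ref{thm:core} shows that $z'=\beta z$ for some $\beta\in\GL_2(F)$. Since $\beta$ fixes the transcendental number $z_1$, it is scalar. Hence $z=z'$.

If $z_1$ is algebraic, both points are CM by Lemma \ref{lem:CM}. Let $\beta,\beta'\in\GL_2(F)$ be non-scalar elements that fix $z$ and $z'$ respectively. The matrices in $M_2(F)$ with eigenvector $(z_1,1)^t$ form a field, so $F[\beta]=F[\beta']$. In the $i$-th embedding, the non-scalar elements of this field have exactly two fixed points, namely $z_i$ and $\bar z_i$. Thus $z_i'\in\{z_i,\bar z_i\}$.

Finally, two points on a leaf of the first foliation lift to points of $\fH^g$ with the same first coordinate. This gives the last assertion for that foliation. The others follow by changing the embedding $F\subset\R$. \qed

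\section{Applications}\label{sec:apps}

\subsection{Proof of Theorem \ref{thm:B}}

Enlarge $F$ so that it serves for both modular embeddings $\varphi$ and $\varphi'$. Passing to subgroups of finite index, we may assume that $\Delta$ and $\Delta'$ lie in one neat congruence subgroup $\Gamma\subset\SL_2(\cO)$. Put $Y:=\Gamma\backslash(\fH^\pm)^g$. The induced maps $C\to Y$ and $C'\to Y$ are algebraic by Borel's theorem. They are nonconstant, so they have finite fibers. Let $S\subset\fH$ be the set of points with algebraic image in $C\times C'$. It suffices to show that $\varphi(S)$ and $\varphi'(S)$ have finite images in $Y$.

Suppose that $\varphi$ and $\varphi'$ map to the same component of $(\fH^\pm)^g$. By Theorem \ref{thm:A} they agree on $S$. They are not equal: otherwise the stabilizer of $\varphi(\fH)$ in $\Gamma$ would be a discrete subgroup of $\SL_2(\R)$ containing the lattices $\Delta$ and $\Delta'$, and $\Delta\cap\Delta'$ would have finite index in $\Delta$. So for $\tau\in S$, the graphs $\varphi(\fH)$ and $\varphi'(\fH)$ are two distinct branches through $\varphi(\tau)$. The image of $\varphi(\tau)$ is therefore a singular point of the reduced curve swept out in $Y$ by $C$ and $C'$. There are finitely many such points.

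Suppose now that the components differ. Then $\varphi(\tau)$ is CM for all $\tau\in S$, by Theorem \ref{thm:A}. The image of $C$ is not a special curve, since $\Delta$ is not arithmetic. By the Andr\'e--Oort theorem \cite{Tsi}, it contains finitely many CM points. Moreover $\varphi'(\tau)$ is obtained from $\varphi(\tau)$ by conjugating a fixed set of coordinates, and this operation commutes with $\Gamma$. So $\varphi'(S)$ has finite image too. \qed

\subsection{Proof of Theorem \ref{thm:C}}

Suppose that $\alpha:=\tau_{f'}/\tau_f$ is a totally real algebraic number. Let $F$ be a totally real field containing $\alpha$ and both Hecke fields. The period ratios of the Galois conjugates of $f$, taken along fixed generators of the two eigenspaces of complex conjugation on $H_1(A_f,\Q)$, define a point $z\in(\fH^\pm)^g$ with $z_1=\tau_f$. The variety $A_z$ is isogenous to the extension of scalars of $A_f$ to $F$. Define $z'$ likewise from $f'$. Both points have algebraic moduli, and $z$ is not CM.

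Theorem \ref{thm:A} gives $z'=\alpha z$. So $A_z$ and $A_{z'}$ are $F$-linearly isogenous over $\Qb$, and the $\lambda$-adic representations of $f$ and $f'$ are isomorphic on an open normal subgroup of $\mathrm{Gal}(\Qb/\Q)$. They are absolutely irreducible on that subgroup, because $f$ is not of CM type \cite{Rib77}. Hence they differ by a character of finite order, and $f'$ is a twist of $f$. This contradiction proves the first assertion.

By Shimura's theorem \cite{Shi}, $L(f,\chi,1)/\Omega_f^+$ and $L(f,\psi,1)/\Omega_f^-$ lie in the compositum of the Hecke field with a cyclotomic field, and likewise for $f'$. So the quotient of $L$-values is $\tau_{f'}/\tau_f$ times a nonzero element of a CM field. The number $\tau_{f'}/\tau_f$ is real, and a real element of a CM field is totally real. The second assertion follows. \qed

\end{document}
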